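\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\title{The coarse Menger theorem and the coarse grid theorem\\ at distance two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The conjectured coarse versions of Menger's theorem and of the grid theorem are
false at distance three. We prove that both hold at distance two, in all finite
graphs. First, for any vertex sets $S,T$, either there are $k$ disjoint
$S$--$T$ paths with no edges between them, or $k-1$ balls, of radius depending
only on $k$, separate $S$ from $T$. This settles the remaining case of the coarse
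Menger conjecture. Second, graphs excluding a fixed planar graph as an induced
minor are uniformly quasi-isometric to graphs of bounded treewidth, as conjectured
by Albrechtsen and Davies. On the way we prove the conjecture of Abrishami et al.\
that coarse balanced separators yield coarse tree-decompositions.
\end{abstract}

\section{Introduction}

\subsection*{Menger's theorem}

The \emph{coarse Menger conjecture} was posed by Albrechtsen, Huynh, Jacobs, Knappe
and Wollan~\cite{AHJKW} and by Georgakopoulos and Papasoglu~\cite{GP}. It says that
if a graph has no $k$ paths between $S$ and $T$ pairwise at distance at least $d$,
then $k-1$ balls of radius $\ell(k,d)$ separate $S$ from $T$. Both groups proved it
for $k=2$. Nguyen, Scott and Seymour~\cite{NSS} disproved it for all $k,d\ge3$, and
later showed that no bounded number of balls suffices, even for
$k=d=3$~\cite{NSS4}. Both of their papers leave open the case $d=2$, in which the
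paths are to be \emph{anticomplete}: disjoint, with no edges between them.

For $d=2$ and $k\ge3$, it was not known whether any bounded number of balls suffices
in general graphs. Gartland, Korhonen and Lokshtanov~\cite{GKL} and Hendrey, Norin,
Steiner and Turcotte~\cite{HNST} found a separator of $C(\Delta)k$ vertices in graphs
of maximum degree $\Delta$. For all $d$, a bounded number of balls suffices in graphs
of bounded genus~\cite{BPP} and in graphs excluding a minor~\cite{Liu}. The sharp
number $k-1$ was known for some classes, including graphs of bounded
pathwidth~\cite{NSS5} and graphs whose cycle space is generated by short
cycles~\cite{Alb}. We prove the sharp statement for all graphs.

\begin{theorem}\label{menger}
For every $k\ge1$ there is $\ell$ such that for every graph $G$ and all
$S,T\subseteq V(G)$, either there are $k$ pairwise anticomplete $S$--$T$ paths, or
there is a set $X$ of at most $k-1$ vertices such that every $S$--$T$ path has a
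vertex within distance $\ell$ of $X$.
\end{theorem}

\subsection*{The grid theorem}

Robertson and Seymour~\cite{RS} proved that graphs excluding a planar minor have
bounded treewidth. Georgakopoulos and Papasoglu~\cite{GP} conjectured a coarse
version for fat minors. Albrechtsen and Davies~\cite{AD} disproved it for $3$-fat
minors, and conjectured that it holds for induced minors. (An \emph{induced minor}
is obtained by deleting vertices and contracting edges.)

For graphs of bounded maximum degree this is Korhonen's theorem~\cite{Kor}.
Hickingbotham, Illingworth, Micek and Walczak~\cite{HIMW} recently made the treewidth
bound polynomial in the degree. With no degree bound, the conclusion was known for
particular excluded graphs, including forests~\cite{NSS3}, $K_4$~\cite{AJKW},
$K_{2,t}$~\cite{ADG} and disjoint unions of cycles~\cite{ABBD}. Chudnovsky, Codsi,
E~S and Lokshtanov~\cite{CCEL} obtained bounds that grow with the number of vertices
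when a biclique is also excluded as an induced minor. We prove the conjecture.

\begin{theorem}\label{grid}
For every planar graph $H$ there are $p,r$ such that every graph with no $H$ induced
minor has a tree-decomposition in which each bag is covered by at most $p$ balls of
radius $r$. Moreover, $p$ is bounded by a polynomial in $|V(H)|$.
\end{theorem}

A graph with such a decomposition is quasi-isometric to a graph of bounded treewidth,
with all constants depending only on $p$ and $r$~\cite{Hic,NSS1}. So
Theorem~\ref{grid} gives the conjecture in its original form. Grids show that
planarity is necessary. A ball of radius $r$ in a graph of maximum degree
$\Delta\ge2$ has at most $\Delta^{r+1}$ vertices, so the theorem also contains the
results of~\cite{Kor,HIMW} just mentioned. It further implies a coarse
Erd\H os--P\'osa theorem for induced planar minors (Corollary~\ref{EP}).

One ingredient is of independent interest. Abrishami, Czy\.zewska, Kluk, Pilipczuk,
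Pilipczuk and Rz\k{a}\.zewski~\cite{ACKPPR} conjectured that if every vertex weighting
of $G$ has a balanced separator covered by $w$ balls of radius $r$, then $G$ has a
tree-decomposition whose bags are covered by boundedly many balls of bounded radius.
For $n$-vertex graphs they obtained $O(w\log n)$ balls of radius $r$, or
$O(w^2\log w)$ balls of radius $O(r(\log w+\log\log n))$; see also~\cite{CCK}. The
following implies their conjecture.

\begin{theorem}\label{decomp}
For every $w\ge1$ there is $M=O(w^5)$ with the following property. Let $G$ be a graph
and $r\ge1$. Suppose that for every set $A$ of at most $M$ vertices, one can delete at
most $w$ balls of radius $r$ so that each remaining component has at most $2|A|/3$
vertices of $A$. Then $G$ has a tree-decomposition in which each bag is covered by at
most $2M$ balls of radius $2Mr$.
\end{theorem}

Our radii in Theorems~\ref{menger} and~\ref{grid} are very large. We do not prove
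versions with radius one, such as the Gartland--Lokshtanov conjecture on dominated
balanced separators (see~\cite{CMPR}).

\subsection*{Method}

Suppose that fewer than $k$ large balls cannot separate $S$ from $T$. We find an
induced subgraph that keeps this property at a smaller scale $s$, and whose balls of
radius $4s$ have at most $Cs$ vertices. The essential point is that $C$ does not
depend on $s$. When $s$ is much larger than $C$, such a graph looks like a subdivision
of another graph, and in a subdivision, disjoint objects can be made anticomplete. The
classical theorems then apply.

The subgraph is built by raising its connectivity one unit at a time. Before each
step we delete almost everything near the part already built, so that later additions
cannot crowd around it. Both the deletion and the addition use one uncrossing lemma,
which raises coarse connectivity by adding edges forming a graph of maximum degree two.

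Repeated sparsification of an induced subgraph was used for bounded degree
in~\cite{Kor,GKL}. Treating the components outside a neighbourhood of the current
subgraph as single objects comes from the proofs for two paths~\cite{AHJKW,GP,NSS}.
The proofs of Theorems~\ref{menger}--\ref{decomp} use only Menger's theorem, the grid
theorem and elementary facts about tree-decompositions.

\section{Notation}

Graphs are finite. Auxiliary graphs may have parallel edges, and numerical parameters
are integers. We write $d_G$ for distance and $B_G(X,r)=\{v:d_G(v,X)\le r\}$, omitting
$G$ when it is clear. The \emph{diameter in $G$} of a vertex set is measured with
$d_G$. A vertex set is \emph{connected} if it is nonempty and induces a connected
subgraph. We write $N(X)$ for the set of vertices outside $X$ with a neighbour in $X$,
and $V(\cP)$ for the union of the vertex sets of a family $\cP$ of paths. An
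\emph{$S$--$T$ path} has one end in $S$ and the other in $T$; it may be a single
vertex. A set \emph{separates} $S$ from $T$ if it meets all such paths.

A set $U\subseteq V(G)$ is \emph{$(j,r)$-linking in $G$} for the pair $(S,T)$ if,
given fewer than $j$ sets of diameter at most $r$ in $G$, some $S$--$T$ path of $G[U]$
avoids them all. For $j=0$ this is vacuous. The property is preserved when we enlarge
$U$, decrease $r$, or replace $G$ by an induced subgraph containing $U$. The last
holds because distances do not decrease in a subgraph.

In Sections~\ref{sec:aug}--\ref{sec:thin} we fix $k\ge1$ and put
\[
K=30k^3,\qquad \lambda=K^k .
\]

\section{The augmentation lemma}\label{sec:aug}

Let $\cB$ be a family of connected sets of a graph $\Gamma$. A \emph{chain} of length
$n\ge1$ is a sequence of $n$ members of $\cB$ in which consecutive members intersect.
It \emph{joins} each vertex of its first member to each vertex of its last. A
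\emph{clump} is a set in which every two vertices, equal or not, are joined by a chain
of length at most $2k^3$.

\begin{lemma}\label{aug}
Let $0\le j<k$, let $S,T\subseteq V(\Gamma)$, and let $E$ be a set of new edges on
$V(\Gamma)$. Suppose that
\begin{enumerate}
\item[(a)] no union of fewer than $j$ clumps separates $S$ from $T$ in $\Gamma$;
\item[(b)] no union of at most $j$ clumps separates $S$ from $T$ in $\Gamma+E$.
\end{enumerate}
Then there is $F\subseteq E$, with at most two edges at each vertex, such that no union
of at most $j$ members of $\cB$ separates $S$ from $T$ in $\Gamma+F$.
\end{lemma}

\begin{proof}
A \emph{cut} is a function $f:V(\Gamma)\to\{-1,0,1\}$ with $f\le0$ on $S$, $f\ge0$ on
$T$, and $|f(u)-f(v)|\le1$ for every edge $uv$ of $\Gamma$. Its zero set separates $S$
from $T$ in $\Gamma$. Cuts are closed under pointwise maximum $\vee$ and minimum
$\wedge$. A cut is \emph{basic} if its zero set is a union of at most $j$ members of
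$\cB$. Let $\cL$ be the closure of the set of basic cuts under $\vee$ and $\wedge$.

\medskip\noindent
\textbf{Claim.} \emph{The zero set of each $g\in\cL$ is a union of at most $j$ clumps.}

\medskip
Every zero of $g$ lies in a member of $\cB$. Take a maximal set of zeros of $g$ in
which no two distinct vertices are joined by a chain of length at most $k^3$. If it
has at most $j$ elements, the claim follows. Suppose instead that it contains distinct
vertices $x_0,\dots,x_j$.

We first reduce to a bounded number of basic cuts. By distributivity, $g$ is a maximum
of terms, each a minimum of basic cuts. For each $a\in\{0,\dots,j\}$ choose a term
vanishing at $x_a$. This term is at most $0$ at every $x_b$. So for each $b$ it
involves a basic cut $f_{ab}$ with $f_{ab}(x_b)\le0$, and necessarily
$f_{ab}(x_a)\ge0$. Put
\[
g'=\bigvee_{a=0}^{j}\ \bigwedge_{b=0}^{j} f_{ab}.
\]
At $x_c$, the term with $a=c$ is at least $0$, and every term is at most $0$. Thus
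$g'$ vanishes at all of $x_0,\dots,x_j$.

The zero sets of the $f_{ab}$ are made from at most $j(j+1)^2\le k^3$ members of $\cB$
in total. For each component of the intersection graph of these members, take the
union of the members in it. The resulting sets $Q_1,\dots,Q_t$ are connected clumps,
and each contains at most one of $x_0,\dots,x_j$. Let $\cL'$ be the closure of the
$f_{ab}$ under $\vee$ and $\wedge$. All zeros of a cut $f\in\cL'$ lie in
$\bigcup_i Q_i$. Let $\kappa(f)$ be the number of sets $Q_i$ containing a zero of $f$.
Then $\kappa(f)\ge j$ by~(a). Also, for $f,f'\in\cL'$,
\[
\kappa(f\vee f')+\kappa(f\wedge f')\le\kappa(f)+\kappa(f').
\]
Indeed, if $Q_i$ contains zeros of both $f$ and $f'$, it contributes $2$ to the right
side. If it contains no zero of $f$, say, then $f$ is constantly $1$ or constantly
$-1$ on $Q_i$, since $Q_i$ is connected. Then one of $f\vee f'$, $f\wedge f'$ agrees
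with $f$ on $Q_i$ and the other with $f'$, so $Q_i$ contributes equally to both sides.

Since $\kappa(f_{ab})\le j$, induction gives $\kappa=j$ throughout $\cL'$. But
$\kappa(g')\ge j+1$. This proves the claim.

\medskip
An edge \emph{crosses} a cut if its ends have values $-1$ and $1$. By the claim
and~(b), every $g\in\cL$ is crossed by an edge of $E$. Choose $F\subseteq E$ minimal
such that every $g\in\cL$ is crossed by an edge of $F$. For each $e\in F$ there is
$g_e\in\cL$ crossed by $e$ and by no other edge of $F$. Orient $e$ from its end with
$g_e=-1$ to its end with $g_e=1$.

Suppose that distinct $e,e'\in F$ have the same tail $v$. Some edge of $F$ crosses
$g_e\wedge g_{e'}$. Such an edge crosses $g_e$ or $g_{e'}$, so by symmetry we may
assume it is $e$. Then $g_{e'}$ is $1$ at the head of $e$ and $-1$ at $v$. So $e$
crosses $g_{e'}$, a contradiction. The same argument with $\vee$ shows that no two
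edges have the same head. Hence $F$ has at most two edges at each vertex.

Finally, suppose that a union $X$ of at most $j$ members of $\cB$ separates $S$ from
$T$ in $\Gamma+F$. Assign $0$ to $X$, assign $-1$ to the components of $(\Gamma+F)-X$
that meet $S$, and assign $1$ elsewhere. This is a basic cut crossed by no edge of
$F$, a contradiction.
\end{proof}

\section{Extending and pruning}

In this section the pair $(S,T)$ is fixed. The first application of Lemma~\ref{aug}
raises the connectivity of a set $Y$ while adding little that is far from $Y$.

\begin{lemma}[Extending]\label{extend}
Let $0\le j<k$ and $r\ge1$. Suppose that $V(G)$ is $(k,Kr)$-linking and $Y$ is
$(j,Kr)$-linking in $G$. Then one can choose at most three shortest paths of each
component of $G-B(Y,r)$, so that $B(Y,r)$ together with the vertices of these paths is
$(j+1,r)$-linking in $G$.
\end{lemma}

\begin{proof}
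Contract each component of $G-B(Y,r)$ to a vertex, and let $S',T'$ be the images of
$S,T$. Let $\Gamma$ be the spanning subgraph whose edges are those of $G[B(Y,r)]$, and
let $E$ consist of the other edges. Take $\cB=\{B_G(y,r):y\in Y\}$. Clumps are subsets
of $B(Y,r)$ of diameter at most $4k^3r\le Kr$ in $G$. So our hypotheses give~(a)
and~(b) of Lemma~\ref{aug} for $S',T'$. Let $F$ be given by that lemma.

Represent each edge of $F$ by an edge of $G$. In each component $D$ of $G-B(Y,r)$,
mark the ends of these edges, one vertex of $S$ if $D$ has one, and one vertex of $T$
if $D$ has one. At most four vertices of $D$ are marked. They lie in a connected union
of at most three shortest paths of $D$; we choose no path if none is marked. Let $Y'$
consist of $B(Y,r)$ and the vertices of all these paths.

Consider at most $j$ sets of diameter at most $r$. If fewer than $j$ of them meet $Y$,
then an $S$--$T$ path of $G[Y]$ avoids them all. Otherwise each lies in a member of
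$\cB$, and some $S'$--$T'$ path of $\Gamma+F$ avoids these members. Expanding its
contracted vertices along the chosen paths gives an $S$--$T$ path of $G[Y']$ that also
avoids them.
\end{proof}

The second application deletes almost everything near a sparse set $Z$, without
reducing the number of balls needed to separate $S$ from $T$. Some care is needed,
because a ball of $G$ can fall into many pieces after the deletion, whereas
Lemma~\ref{aug} requires connected sets.

\begin{lemma}[Pruning]\label{prune}
Let $S\cap T=\emptyset$ and $c\ge1$, and let $V(G)$ be $(k,\lambda c)$-linking in $G$.
Let $Z\subseteq V(G)$ have at most $C$ vertices in each ball of radius $\lambda c$.
Then there is a family $\cR$ of paths of length at most $\lambda c$, each rooted at an
end in $Z$, with at most $k(C+2)$ paths for each root, such that
\[
\bigl(V(G)\setminus B(Z,c)\bigr)\cup V(\cR)
\]
is $(k,c)$-linking in $G$.
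\end{lemma}

\begin{proof}
All distances and balls in this proof are taken in $G$. Put $h(v)=d(v,Z)$, and fix a
breadth-first search forest rooted at $Z$. If $h(v)$ is finite, let $z(v)$ be the root
of the tree containing $v$. The \emph{ray} of $v$ is the path of the forest from $v$ to
$z(v)$. It has length $h(v)$, and it contains the ray of each of its vertices.

Put $r_j=K^{k-j}c$. We construct sets
$\emptyset=W_0\subseteq W_1\subseteq\dots\subseteq W_k$, each a union of rays, such that
\[
U_j=\{v:h(v)>r_j\}\cup W_j
\]
is $(j,r_j)$-linking in $G$. Each step adds at most $C+2$ rays for each root, all of
length at most $\lambda c$. The case $j=k$ is the lemma. Suppose that $W_j$ is given,
with $j<k$. Put $r=r_{j+1}$ and $O=\{v:h(v)>2r\}$. Since $r_j=Kr$,
\begin{equation}\label{low}
\text{every $v\in U_j$ with $h(v)\le4r$ belongs to $W_j$.}
\end{equation}

\medskip\noindent\emph{The auxiliary graph.}
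We define a graph $\Gamma$ on $V(G)$ with three types of edges. Each edge has a
\emph{route}, which is a walk of $G$ between its ends.
\begin{enumerate}
\item[(i)] Every edge of $G[O]$ is an edge of $\Gamma$, and is its own route.
\item[(ii)] Distinct $z_1,z_2\in Z$ are joined if $G$ has an edge $v_1v_2$ with
$z(v_i)=z_i$ and $h(v_i)\le4r$ for $i=1,2$. Choose one such edge for the pair. The route
consists of this edge and the rays of its ends.
\end{enumerate}
Let $W$ be the union of $W_j$ and the rays chosen in~(ii).
\begin{enumerate}
\item[(iii)] Let $w\in W$ with $h(w)\le4r$. Join $u$ to $z(w)$ whenever
$u\in O\cap B(w,r)$ or $u=w\notin Z$. The route is a shortest path from $u$ to $w$
followed by the ray of $w$.
\end{enumerate}
All these routes lie in $\{v:h(v)>r\}\cup W$. By~(ii),
\begin{equation}\label{roots}
\text{if $Q$ is connected in $G$ and $h\le4r$ on $Q$, then $z(Q)$ is connected in
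$\Gamma$.}
\end{equation}
Let $E$ have a new edge from $v$ to $z(v)$ for each $v$ with $0<h(v)\le2r+1$. Its route
is the ray of $v$. Let $\cB$ consist of the connected sets of $\Gamma$ that have
diameter at most $12r$ in $G$.

\medskip\noindent\emph{Applying Lemma~\ref{aug}.}
Let $P$ be an $S$--$T$ path of $G$. If an edge $uv$ of $P$ is not in $G[O]$, then
$h(u),h(v)\le2r+1$. Replace each such edge by the sequence $u,z(u),z(v),v$, omitting
consecutive repetitions. This gives an $S$--$T$ walk of $\Gamma+E$ inside $B(P,3r)$.
If $P$ lies in $U_j$, then by~\eqref{low} we can use edges of type~(iii) in place of
edges of $E$, and obtain such a walk in $\Gamma$.

For every clump $Q$, the set $B(Q,3r)$ has diameter at most $(24k^3+6)r\le r_j$ in $G$.
So~(a) of Lemma~\ref{aug} holds because $U_j$ is $(j,r_j)$-linking, and~(b) holds
because $V(G)$ is $(k,\lambda c)$-linking. Let $F$ be given by that lemma, and let
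$W_{j+1}$ be the union of $W$ and the routes of the edges of $F$.

The ends of an edge of type~(ii) are at distance at most $8r+1\le\lambda c$. So we have
added at most $C+2$ rays for each root, each of length at most $4r\le\lambda c$. The set
$U_{j+1}$ contains $U_j$ and the routes of all edges of $\Gamma+F$.

\medskip\noindent
\textbf{Claim.} \emph{For each $x\in U_j$ there is $B_x\in\cB$ that contains an end of
every edge of $\Gamma+E$ whose route meets $B(x,r)$.}

\medskip
Put $\pi(v)=v$ for $v\in O$, and $\pi(v)=z(v)$ otherwise. Let $B_x$ be the vertex set of
the component of $\Gamma[B(x,6r)]$ containing $\pi(x)$. Then $B_x\in\cB$.

First we show that $\pi(B(x,r))\subseteq B_x$. This is clear if $B(x,r)\subseteq O$.
Otherwise $h(x)\le3r$, so $x\in W_j$ by~\eqref{low}, and $h\le4r$ on $B(x,r)$. The set
$z(B(x,r))$ lies in $B(x,5r)$ and is connected in $\Gamma$ by~\eqref{roots}. Every
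vertex of $O\cap B(x,r)$ is adjacent to $z(x)$ by~(iii). The assertion follows.

Now let $y\in B(x,r)$ lie on the route of an edge $e$, so that $\pi(y)\in B_x$. If $e$
has type~(i) or lies in $E$, then $\pi(y)$ is an end of $e$. If $e$ has type~(ii)
or~(iii), there is $w\in W$ such that
\[
h(w)\le4r,\qquad d(y,w)\le r,\qquad z(w)\text{ is an end of }e.
\]
Indeed, take $w=y$ if $y$ is on one of the rays used to define the route, and otherwise
take the vertex $w$ from~(iii). If $y\in O$, then $\pi(y)=y$ is adjacent to $z(w)$
by~(iii), and $z(w)\in B(x,6r)$. If $y\notin O$, let $Q$ be a shortest path from $y$ to
$w$. Then $h\le3r$ on $Q$, so $z(Q)$ is connected in $\Gamma$, lies in $B(x,5r)$, and
contains both $\pi(y)$ and $z(w)$. In either case $z(w)\in B_x$. This proves the claim.

\medskip
Finally, consider at most $j$ sets $X_i$ of diameter at most $r$. If fewer than $j$ of
them meet $U_j$, then an $S$--$T$ path of $G[U_j]$ avoids them all. Otherwise choose
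$x_i\in X_i\cap U_j$ for each $i$. Some $S$--$T$ path of $\Gamma+F$ avoids every
$B_{x_i}$, and it has at least one edge because $S\cap T=\emptyset$. By the claim, the
routes of its edges avoid every $X_i$. They form an $S$--$T$ walk of $G[U_{j+1}]$. Hence
$U_{j+1}$ is $(j+1,r)$-linking.
\end{proof}

\section{A thin induced subgraph}\label{sec:thin}

We now alternate pruning and extending. For the grid theorem we need to treat several
pairs at once. A \emph{$(k,m,L)$-system} consists of a graph $G$, a set
$A\subseteq V(G)$, and pairs $(S_1,T_1),\dots,(S_m,T_m)$, not necessarily distinct,
such that:
\begin{itemize}
\item every ball of radius $L$ contains at most $m$ vertices of $A$;
\item for each $i$, the sets $S_i,T_i$ are disjoint subsets of $A$, and $V(G)$ is
$(k,L)$-linking in $G$ for $(S_i,T_i)$.
\end{itemize}
For $Z\subseteq V(G)$, we call $(G,Z)$ \emph{$(C,s)$-thin} if $B_G(Z,s)=V(G)$ and every
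ball of radius $4s$ has at most $Cs$ vertices, at most $C$ of which are in $Z$.

\begin{proposition}\label{thin}
For all $k,m\ge1$ there are $C,\Lambda\ge1$ such that the following holds for every
$s\ge1$. Every $(k,m,\Lambda s)$-system has an induced subgraph $G^*$ and a set $Z$ with
$A\subseteq Z\subseteq V(G^*)$, such that $(G^*,Z)$ is $(C,s)$-thin and $V(G^*)$ is
$(k,4s)$-linking in $G^*$ for every pair $(S_i,T_i)$.
\end{proposition}

\begin{proof}
Put $\mu=2\lambda K$, $\Lambda=4\mu^{km}$, and $R_q=4s\mu^{km-q}$ for $0\le q\le km$.
Define
\[
C_0=m,\qquad C_{q+1}=C_q+mk\Lambda C_q(C_q+2)+6(\Lambda+1).
\]
The numbers $\Lambda$ and $C_q$ do not depend on $s$. Call a path \emph{short} if it has
at most $s$ vertices.

For $q=0,\dots,km$ we construct an induced subgraph $G_q$ of $G$, a family $\cP_q$ of
short paths of $G_q$ that includes each vertex of $A$ as a one-vertex path, and numbers
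$j_1,\dots,j_m\in\{0,\dots,k\}$ with sum $q$, such that:
\begin{enumerate}
\item[(I1)] $V(G_q)$ is $(k,R_q)$-linking in $G_q$ for each $(S_i,T_i)$;
\item[(I2)] $V(\cP_q)$ is $(j_i,R_q)$-linking in $G_q$ for each $(S_i,T_i)$;
\item[(I3)] every ball of radius $R_q$ in $G_q$ meets at most $C_q$ members of $\cP_q$.
\end{enumerate}
Start with $G_0=G$ and the one-vertex paths of $A$. Suppose that stage $q<km$ is
complete. Put $r=R_{q+1}$ and $c=Kr$, so that $r\ge4s$ and $R_q=2\lambda c$. Let
$Y=V(\cP_q)$, and form $Z_q$ by choosing one vertex from each member of $\cP_q$.

\medskip\noindent\emph{Pruning.}
Apply Lemma~\ref{prune} to $G_q$, $Z_q$ and $c$, separately for each of the $m$ pairs.
Each resulting path can be cut into at most $\lambda c/s+1\le\Lambda$ short paths. Add
all these pieces to $\cP_q$ to form $\cP'$.

If one of the paths from Lemma~\ref{prune} meets $B_{G_q}(x,r)$, then its root is within
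distance $r+\lambda c\le R_q$ of $x$. By~(I3) there are at most $C_q$ such roots. So
every ball of radius $r$ in $G_q$ meets at most $C_q+mk\Lambda C_q(C_q+2)$ members of
$\cP'$.

Let $G_{q+1}$ be the subgraph of $G_q$ induced on
$\bigl(V(G_q)\setminus B_{G_q}(Z_q,c)\bigr)\cup V(\cP')$. For the rest of this step,
distances are taken in $G_{q+1}$. The bound just proved remains true. For every $i$, the
set $V(G_{q+1})$ is $(k,c)$-linking and $Y$ is $(j_i,c)$-linking in $G_{q+1}$. In
particular~(I1) holds at stage $q+1$. Also
\begin{equation}\label{near}
B(Y,c-s)\subseteq V(\cP').
\end{equation}

\medskip\noindent\emph{Extending.}
Choose $i$ with $j_i<k$, and apply Lemma~\ref{extend} to $G_{q+1}$, $Y$, $r$ and
$(S_i,T_i)$. Cut each chosen shortest path into consecutive disjoint short pieces, all
but the last having exactly $s$ vertices. Call a piece \emph{new} if it has a vertex
outside $V(\cP')$. Add the new pieces to $\cP'$ to form $\cP_{q+1}$. By~\eqref{near},
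$V(\cP_{q+1})$ contains $B(Y,r)$, and it contains all the chosen paths. So~(I2) holds
with $j_i$ increased by one.

Suppose that $B(x,r)$ meets a new piece. By~\eqref{near},
\[
d(x,Y)>c-2s-r>2r.
\]
So $B(x,r)$ lies in a single component $D$ of $G_{q+1}-B(Y,r)$, and any two of its
vertices are at distance at most $2r$ in $D$. It therefore meets each shortest path of
$D$ within $2r+1$ consecutive vertices. Hence it meets at most
$3(2r/s+2)\le6(\Lambda+1)$ new pieces. This proves~(I3).

\medskip
At stage $km$, every $j_i$ equals $k$, and $R_{km}=4s$. Let $G^*=G[V(\cP_{km})]$ and
$C=C_{km}$, and form $Z$ by choosing one vertex from each member of $\cP_{km}$. The
conclusions follow from~(I2) and~(I3).
\end{proof}

\section{From thin graphs to subdivisions}

\begin{lemma}\label{necks}
For every $C\ge1$ there is $s\ge1$ with the following property. If $(G,Z)$ is
$(C,s)$-thin, then $V(G)$ can be partitioned into connected sets of diameter at most
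$4s$ in $G$, called \emph{necks} and \emph{bodies}, such that:
\begin{itemize}
\item the necks are pairwise anticomplete, and so are the bodies;
\item each neck is disjoint from $Z$ and has neighbours in at most two bodies.
\end{itemize}
\end{lemma}

\begin{proof}
Put $p=6C+1$, $t=3^p$, $b=2Ct$ and $s=2t(Cb+C+1)$. Divide $\{s+1,\dots,2s\}$ into $s/t$
intervals of $t$ integers. Each $z\in Z$ has $s/t$ disjoint \emph{shells}, namely the
sets $\{v:d(z,v)\in I\}$ for these intervals $I$.

We greedily choose one shell for each $z\in Z$, so that the chosen shells have at most
$b$ vertices each, are pairwise disjoint, and avoid $Z$. To see that this is possible,
consider the next vertex $z$. At most $Cs/b=s/(2t)$ of its shells have more than $b$
vertices. A previously chosen shell that meets $B(z,2s)$ has its centre in $B(z,4s)$. So
at most $Cb+C<s/(2t)$ vertices of $B(z,2s)$ lie in $Z$ or in previously chosen shells.
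Thus some shell of $z$ is available.

Fix $z$, and let $I_0$ be the interval of its chosen shell. For an interval
$I\subseteq I_0$, let $G_I$ be the subgraph induced on $\{v:d(z,v)\in I\}$. A component
of $G_I$ is \emph{crossing} if it has vertices at both distances $\min I$ and $\max I$
from $z$. Let $n(I)$ be the number of crossing components. Any path from distance at
most $\min I$ to distance at least $\max I$ has a subpath in $G_I$ from distance
$\min I$ to distance $\max I$. Consequently, if $I'\subseteq I$, each crossing component
of $G_I$ contains a crossing component of $G_{I'}$, and so $n(I')\ge n(I)$.

Trisect $I_0$ repeatedly, for $p$ generations. We claim that some interval $I$ in this
process has consecutive thirds $I_1,I_2,I_3$ with
\[
n(I_1)=n(I_2)=n(I_3)=n(I).
\]
Otherwise the average value of $n$ rises by at least $1/3$ in each generation. Its
average over the $t$ one-element intervals is then at least $p/3>2C$. This is
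impossible, since the shell has at most $2Ct$ vertices.

Fix such an $I$. Each crossing component $D$ of $G_I$ contains exactly one crossing
component $D_a$ of $G_{I_a}$, for $a=1,2,3$. Define the \emph{neck} $M_D$ to be the
vertex set of the component of $D-V(D_1\cup D_3)$ containing $D_2$. It has no vertex at
distance $\min I$ from $z$, because a path in $D$ from such a vertex to $D_2$ must meet
$D_1$. Likewise it has none at distance $\max I$. So all neighbours of $M_D$ lie in $D$,
and therefore
\[
N(M_D)\subseteq V(D_1)\cup V(D_3).
\]

Do this for all $z$ and $D$. Let the \emph{bodies} be the vertex sets of the components
left after deleting all necks. The graphs $D$ are pairwise disjoint, so each $D_1$ and
each $D_3$ avoids all necks and lies in a single body. This proves the two listed
properties.

For each $z$, every path from $B(z,s)$ to $V(G)\setminus B(z,2s)$ crosses some $D$ defined
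for $z$, and hence meets $D_2\subseteq M_D$. Each body meets some $B(z,s)$, and so is
contained in $B(z,2s)$. Each neck also lies in a ball of radius $2s$. This gives the
diameter bound.
\end{proof}

An \emph{induced subdivision model} of a simple graph $J$ in $G$ is a family of pairwise
disjoint connected sets $D_x\subseteq V(G)$, for $x\in V(J)\cup E(J)$, such that two of
them are joined by an edge of $G$ exactly when they correspond to an edge of $J$ and one
of its ends.

Given such a model, every minor $H$ of $J$ is an induced minor of $G$. Indeed, replace
each branch set in $J$ by the union of the sets $D_x$ for its vertices and internal
edges. For each edge of $H$, choose one edge $e$ of $J$ representing it, and add $D_e$ to
one of the two branch sets concerned. No unwanted adjacencies arise.

Both main theorems follow from the next result, which converts coarse connectivity in
$G$ into ordinary connectivity in $J$.

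\begin{theorem}\label{transfer}
For all $k,m\ge1$ there is $L=L(k,m)\ge1$ with the following property. For every
$(k,m,L)$-system there are a graph $J$, an induced subdivision model $(D_x)$ of $J$ in
$G$, and a map $\varphi:A\to V(J)$ with $a\in D_{\varphi(a)}$ for all $a\in A$, such that
for each $i$ there are $k$ disjoint $\varphi(S_i)$--$\varphi(T_i)$ paths in $J$.
\end{theorem}

\begin{proof}
Take $C,\Lambda$ from Proposition~\ref{thin}, then take $s$ from Lemma~\ref{necks}, and
put $L=\Lambda s$. Obtain $(G^*,Z)$ from the proposition, and partition $V(G^*)$ by the
lemma. Let the vertices of $J$ be the bodies. Join two distinct bodies if some neck has
neighbours in both, and choose one such neck to represent the edge. Since $G^*$ is an
induced subgraph of $G$, this is an induced subdivision model in $G$. Each
$a\in A\subseteq Z$ lies in a body, which we call $\varphi(a)$.

Given fewer than $k$ bodies, some $S_i$--$T_i$ path of $G^*$ avoids them, because
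$V(G^*)$ is $(k,4s)$-linking in $G^*$. The bodies visited by this path give a
$\varphi(S_i)$--$\varphi(T_i)$ walk in $J$. Now apply Menger's theorem in $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{menger}]
Let $\ell=L(k,1)$. Form $G^+$ by attaching a new pendant path of length $\ell+1$ to each
vertex of $S$, and another to each vertex of $T$. Let $S^+,T^+$ be the two sets of free
ends. They are disjoint, and each ball of radius $\ell$ in $G^+$ contains at most one
vertex of $A=S^+\cup T^+$.

Suppose that $V(G^+)$ is $(k,\ell)$-linking for $(S^+,T^+)$, and apply
Theorem~\ref{transfer}. For each of the $k$ disjoint paths of $J$, take the union of the
sets $D_x$ over its vertices and edges. These $k$ unions are connected and pairwise
anticomplete, and each meets both $S^+$ and $T^+$. So each contains an $S$--$T$ path
of~$G$.

Otherwise, fewer than $k$ sets of diameter at most $\ell$ separate $S^+$ from $T^+$ in
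$G^+$. Map each pendant path to its vertex of attachment. The images of these sets have
diameter at most $\ell$ in $G$. They separate $S$ from $T$, since an $S$--$T$ path
avoiding them would extend to an $S^+$--$T^+$ path avoiding the original sets. Form $X$
by choosing one vertex from each nonempty image.
\end{proof}

\section{Tree-decompositions}

We prove Theorem~\ref{decomp} by the usual recursion on balanced separators. The
difficulty is that balls must sometimes be merged, so their radii can grow. Following
the approach of~\cite{ACKPPR}, we give each ball a weight exponential in its radius, and
arrange that the total weight rises by a bounded amount in each step. The new
observation is that the total weight then stays bounded: a sum of few powers of two
cannot enter an interval of integers that all have many ones in binary.

\begin{proof}[Proof of Theorem~\ref{decomp}]
Put
\[
n=w+1,\quad a=\lceil\log_2n\rceil,\quad b=2a+4,\quad M=3n(4^b+2),\quad
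\Omega=(2^{M+1}-1)2^{a+1}.
\]
Thus $M=O(w^5)$. A \emph{token} is a pair $(v,i)$ with \emph{centre} $v\in V(G)$ and
\emph{level} $i\ge1$. It \emph{covers} $B(v,ir)$ and has \emph{weight} $2^i$. A set of
tokens is \emph{light} if it has at most $M$ members, their centres are distinct, and
their total weight is less than $\Omega$. In a light set, every level is at most
$M+a+1\le2M$.

We prove the following by induction on $|D|$. If $D$ is connected and $N(D)$ is covered
by a light set $\cC$, then $G[D\cup N(D)]$ has a tree-decomposition in which some bag
contains $N(D)$ and each bag is covered by at most $2M$ balls of $G$ of radius $2Mr$. The
theorem follows by applying this to each component of $G$, with $\cC=\emptyset$.

Apply the hypothesis to the set of centres of $\cC$. Let $X$ consist of the centres of
the resulting balls and one vertex of $D$, and put $\Sigma=B(X,r)$. Then $|X|\le n$, and
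each component of $G-\Sigma$ contains at most $2M/3$ centres of $\cC$. Take
$N(D)\cup(D\cap\Sigma)$ as the root bag. It is covered by at most $M+n\le2M$ balls of
radius $2Mr$.

Let $D'$ be the vertex set of a component of $G[D\setminus\Sigma]$. Then $|D'|<|D|$, and
the root bag contains $N(D')$. It suffices to cover $N(D')$ by a light set, since we can
then attach the decomposition given by induction to the root. Let $Q$ be the vertex set
of the component of $G-\Sigma$ containing $D'$. We have
\[
N(D')\subseteq\Sigma\cup(N(D)\cap Q).
\]
Keep the tokens of $\cC$ with centre in $Q$. Call any other token $(v,i)$ \emph{far} if
$d(v,X)\ge(a+2)r$, and \emph{near} otherwise.

\medskip\noindent\emph{Far tokens.}
Suppose that a far token $(v,i)$ covers $y\in Q$. A shortest path from $v$ to $y$ meets
$B(x,r)$ for some $x\in X$, and does so at distance at least $(a+1)r$ from $v$. Hence
\[
r<d(x,y)\le r+ir-(a+1)r=(i-a)r.
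\]
If there are far tokens, let $i^*$ be their largest level. Replace all of them by the
tokens $(x,i^*-a)$ for $x\in X$, or by nothing if $i^*\le a$. Every vertex of $Q$ that was
covered remains covered. The weight does not increase, since $n2^{i^*-a}\le2^{i^*}$.

\medskip\noindent\emph{Near tokens.}
Assign each near token to some $x\in X$ within distance $(a+2)r$ of its centre. Consider
the tokens assigned to one $x$, and let $(v^*,i^*)$ be one of largest level. All their
centres are within distance $br$ of $v^*$. Discard those of level at most $i^*-b$, since
their balls lie in $B(v^*,i^*r)$. If at least $4^b$ tokens remain, replace them all by
$(v^*,i^*+b)$. This token covers their balls, and its weight $4^b\cdot2^{i^*-b}$ is at
most their total weight. Thus at most $4^b$ tokens remain for each $x$, and the weight
has not increased.

\medskip
Finally add the tokens $(x,1)$ for $x\in X$, and keep only the largest token at each
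centre. The resulting set covers $N(D')$ and has at most
\[
2M/3+n+n4^b+n=M
\]
members. Its weight is less than $\Omega+2n\le\Omega+2^{a+1}$. This weight is a sum of at
most $M$ powers of two, so it has at most $M$ ones in binary. But every integer in
$[\Omega,\Omega+2^{a+1})$ has at least $M+1$ ones. So the weight is less than $\Omega$,
and the set is light.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{grid}]
By the grid theorem~\cite{RS}, there is $w\ge1$ such that every graph with no $H$ minor
has treewidth less than $w$. By Chekuri and Chuzhoy~\cite{CC}, $w$ can be taken
polynomial in $|V(H)|$. Take $M$ from Theorem~\ref{decomp}, and put $L=L(w+1,2^M)$.

Let $G$ have no $H$ induced minor. It suffices to verify the hypothesis of
Theorem~\ref{decomp} with $r=L$. Let $A\subseteq V(G)$ with $|A|\le M$. If $|A|\le1$,
delete $B(A,L)$. Otherwise consider the ordered partitions $(S,T)$ of $A$ with
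$|S|,|T|\le2|A|/3$. There is at least one, and there are at most $2^M$.

Suppose that for one of these partitions, $V(G)$ is not $(w+1,L)$-linking. Then at most
$w$ balls of radius $L$ separate $S$ from $T$. After deleting them, each component misses
$S$ or misses $T$, so it has at most $2|A|/3$ vertices of $A$, as required.

Otherwise these partitions, repeated if necessary, form a $(w+1,2^M,L)$-system. Let $J$
and $\varphi$ be given by Theorem~\ref{transfer}. Every minor of $J$ is an induced minor
of $G$, so $J$ has treewidth less than $w$. By the standard balanced separator property
of tree-decompositions, there is $X\subseteq V(J)$ with $|X|\le w$ such that each
component of $J-X$ contains $\varphi(a)$ for at most half of the elements $a\in A$.

Partition $A$ into the preimages of the components of $J-X$, and singletons for the
elements mapped into $X$. Every class has size at most $|A|/2$. Add classes to a set $S$
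in order of decreasing size until $|S|\ge|A|/3$. Then $|S|\le2|A|/3$, so
$(S,A\setminus S)$ is one of our partitions. But $X$ separates $\varphi(S)$ from
$\varphi(A\setminus S)$ in $J$, although these sets are joined by $w+1$ disjoint paths.
This contradiction completes the proof.
\end{proof}

\begin{corollary}\label{EP}
For every connected planar graph $H$ and every $k\ge1$ there are $p,r$ with the following
property. Every graph $G$ either has $k$ pairwise anticomplete induced subgraphs, each
with an $H$ induced minor, or has a set $X$ of at most $p$ vertices such that $G-B(X,r)$
has no $H$ induced minor.
\end{corollary}

\begin{proof}
Suppose that the first outcome fails. Then $G$ excludes the disjoint union of $k$ copies
of $H$ as an induced minor, so it has a tree-decomposition as in Theorem~\ref{grid}. For
each connected set $U$ such that $G[U]$ has an $H$ induced minor, the bags meeting
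$U\cup N(U)$ form a subtree. No $k$ of these subtrees are pairwise disjoint. Packing and
covering numbers are equal for subtrees of a tree, so at most $k-1$ nodes meet all the
subtrees. Take the balls covering their bags, and increase the radii by one. These balls
meet every such $U$.
\end{proof}

\end{document}
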